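\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,latexsym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proof}{{\bf Proof:\ }}{\hfill$\Box$\medskip}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KT}{\mathrm{KT}_1}

\begin{document}

\title{Waking up a network takes $\tilde\Theta(n^{3/2})$ messages}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
One vertex of an $n$-vertex network is awake, and each of the others sleeps until a message reaches it. Vertices know the IDs of their neighbors, and a message holds $O(\log n)$ bits. How many messages does it take to wake everybody up? We show that $\tilde\Theta(n^{3/2})$ messages are necessary and sufficient. Our randomized algorithm works in asynchronous networks, also when an adversary wakes any set of vertices at any times. It combines random $k$-out sampling with xors of edge names. No subquadratic bound was known for this problem. The lower bound holds for all randomized algorithms, even synchronous ones that run in polynomial time. As an application, we get tight bounds, up to logarithmic factors, for spanning trees and minimum spanning trees under adversarial wake-up.
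\end{abstract}

\section{Introduction}\label{S-intro}

Flooding is the obvious way of passing information from one vertex of a network to all the others. It uses every edge, and for a long time this was thought to be unavoidable. King, Kutten and Thorup~\cite{KKT15} showed that $\tilde O(n)$ messages suffice if vertices know the IDs of their neighbors. Their algorithm and its successors, however, need every vertex to start on its own, before hearing from anybody. (See Section~\ref{sub-prev}.)

Suppose instead that a vertex does nothing until it is contacted. Can flooding still be beaten with short messages? This is the \emph{wake-up} problem. Its message complexity in this model was left unresolved by Robinson and Tan~\cite{RT}, who point out that the known asynchronous algorithm fails on it. We determine the complexity up to logarithmic factors.

Our algorithm grew out of the spanning forest protocol of Holm, King, Thorup, Zamir and Zwick~\cite{HKTZZ19}. In that protocol each vertex contributes $k$ random edges and a short xor of edge names, and the xors are used to find the edges that the sample missed.

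\subsection{Our results}\label{sub-results}

We work in the asynchronous $\KT$ CONGEST model.

\begin{definition}[Wake-up]
The network is a connected simple graph $G=(V,E)$. Vertices have distinct IDs in $\{0,\ldots,N-1\}$. Each vertex knows its own ID, the IDs of its neighbors, $N$, and a number $n$ with $|V|\le n=O(|V|)$ and $N=n^{O(1)}$. Messages have $O(\log n)$ bits and suffer arbitrary finite delays. A vertex sleeps until it receives a message or is woken by an adversary, who wakes at least one vertex. The goal is to wake all vertices. If the adversary wakes only one vertex, we speak of a \emph{single start}.
\end{definition}

Wake-up from a single start is the classical broadcast problem. Logarithms are to base~2. High probability means $1-n^{-a}$, for any desired constant~$a$. The graph is fixed in advance, but the adversary may see all random bits when choosing delays and wake-up times.

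\begin{theorem}[Main Theorem]\label{T-main}
Wake-up can be solved, with high probability, using $O(n^{3/2}\log^{3/2}n)$ messages, and using $O(n^{3/2}\log^{1/2}n)$ messages from a single start. Every algorithm that succeeds with probability $1/2$ needs $\Omega(n^{3/2}/\log n)$ messages, even from a single start.
\end{theorem}

Both halves are special cases of sharper statements, which show that the cost is due to vertices of low degree.

\begin{theorem}[Upper bound]\label{T-upper}
Let $c$ be a large enough constant, and let $k$ be a power of two, known to all vertices, with $c\log n\le k\le 2\sqrt{n\log n}$. Let $s$ be the number of vertices of degree less than $d=(cn\log n)/k$. With high probability, wake-up from a single start can be solved using
\[ O\left(nk+\frac{s}{k}\,n\log n\right) \]
messages. For a general start the bound is larger by a factor of $O(\log n)$.
\end{theorem}

\begin{theorem}[Lower bound]\label{T-lower}
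Let $c'\log^2 n\le s\le n/2$, where $c'$ is a large enough constant. Consider connected graphs, with IDs below $n^3$, in which at most $s$ vertices are leaves and all other vertices have degree at least $n/7$. Suppose that on each such graph, with probability at least $1/2$, an algorithm solves wake-up from a single start using at most $M$ messages. Then $M=\Omega(n\sqrt s/\log n)$. This holds even with shared randomness, and even for synchronous algorithms that use $n^{O(1)}$ rounds.
\end{theorem}

Theorem~\ref{T-main} follows by taking $k\approx\sqrt{n\log n}$ in Theorem~\ref{T-upper} and $s=\lfloor n/2\rfloor$ in Theorem~\ref{T-lower}. The two bounds are in fact nearly equal for every~$s$: on the graphs of Theorem~\ref{T-lower}, the choice $k\approx\sqrt{s\log n}$ gives $O(n\sqrt{s\log n})$ messages. At the other extreme, a graph of minimum degree $\Omega(n)$ can be woken from a single start with $O(n\log n)$ messages.

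Some limit on time is needed in the synchronous lower bound. With exponential time, a depth-first search can encode the list of visited vertices in the pause between two messages. Knowledge of~$n$ is not needed for Theorem~\ref{T-main}; see Appendix~\ref{A-n}. We make no attempt to optimize time, which in our algorithm may be as large as the number of messages.

\subsection{Previous results in the $\KT$ model}\label{sub-prev}

Awerbuch, Goldreich, Peleg and Vainish~\cite{AGPV90} introduced the model. They proved that broadcast needs $\Omega(|E|)$ messages if IDs may only be compared, or if the algorithm is deterministic and the ID space is very large. Kutten et al.~\cite{KPPRT15} proved the same bound for randomized algorithms when vertices do not know their neighbors.

King, Kutten and Thorup~\cite{KKT15} build a spanning tree with $\tilde O(n)$ messages in a synchronous network with a simultaneous start. Faster algorithms that use more messages were given by Ghaffari and Kuhn~\cite{GK18} and by Gmyr and Pandurangan~\cite{GP18}. Theorem~\ref{T-lower} shows that the assumption about the start is worth a polynomial factor.

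The closest algorithm to ours is that of Mashreghi and King~\cite{MK18}. It is asynchronous and uses $O(n^{3/2}\log^{3/2}n)$ messages, provided that all vertices are awake at the start. It waits for low-degree vertices to announce themselves, which sleeping vertices never do. We obtain the same bound without this assumption. From~\cite{MK18} we borrow the separate treatment of low-degree vertices, and the idea of dominating the remaining vertices by about $\sqrt n$ centers.

Robinson and Tan~\cite{RT} solve wake-up with $O(n\log n)$ messages of \emph{unbounded} length. They also show that $\Omega(n^{1+1/t})$ messages are needed to finish in $t+1$ time units, for $3\le t=o(\log n)$. Their hard graphs attach one sleeping neighbor to each of many awake vertices, and so do ours, but their argument relies on the time limit. To the best of our knowledge, the best bounds for general randomized algorithms with short messages and no time limit were the trivial ones, $\Omega(n)$ and $O(|E|)$.

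\subsection{Sampling when only awake vertices can sample}\label{sub-kout}

In a random \emph{$k$-out subgraph}, each vertex picks $k$ of its edges at random, or all of them if it has at most~$k$. Holm et al.~\cite{HKTZZ19} proved that for $k\ge c\log n$ only $O(n/k)$ edges, in expectation, join different components of the sample. Chen and Chen~\cite{CC26} extended this to all $k\ge2$. With $k=\sqrt n$, the missed edges are few enough to be decoded from $\tilde O(\sqrt n)$ bits of xors per vertex~\cite{HKTZZ19}.

We keep this plan, but the theorem itself fails when sleeping vertices cannot sample. Attach a leaf to each vertex of a clique, and start in the clique. Only about $k$ leaves are picked, and a linear number of edges is left over.

Two changes are therefore needed. First, we prove a one-sided sampling theorem (Theorem~\ref{T-sample}). It says that the exploration gets stuck only $O(s+n/d)$ times. Second, as this number may be linear in~$n$, we get unstuck at a cost of $\tilde O(n/k)$ messages, instead of the $\tilde O(n)$ of~\cite{KKT15}. Here the sample is used again, to gather the xors at only $n/k$ vertices.

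\subsection{Applications in distributed computing}\label{sub-app}

Our algorithm ends with a unique leader and a spanning tree rooted at it. Given a spanning tree, a minimum spanning tree can be computed asynchronously, with high probability, using $\tilde O(n)$ further messages, when weights are polynomially bounded integers~\cite{MK18}. Conversely, a vertex must wake up in order to produce an output. Hence:

\begin{corollary}
Under adversarial wake-up, electing a leader known to all, constructing a spanning tree, and constructing a minimum spanning tree all have randomized message complexity $\tilde\Theta(n^{3/2})$ in the asynchronous $\KT$ CONGEST model.
\end{corollary}

\section{Proof of the upper bound}\label{S-upper}

\subsection{Overview of the algorithm}

Most of the work goes into a \emph{traversal}, in which a single token leaves an initiator, visits all vertices and returns. Only one message is in transit at any time, so delays have no effect. The token carries $O(1)$ words of $O(\log n)$ bits. Longer data is moved by shuttling it back and forth. Several initiators are dealt with in Section~\ref{sub-many}.

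A vertex is \emph{light} if its degree is at most~$k$, and \emph{heavy} otherwise. A \emph{region} is a connected component of the subgraph induced by the heavy vertices. A light vertex can afford to use all its edges. A region is explored by a \emph{scan}, which follows sampled edges for as long as it can, and then \emph{searches} for an edge that the sample missed.

\subsection{Opening, enrolling and scanning}\label{sub-scan}

Each vertex is \emph{processed} at most once. Light vertices are \emph{opened} and heavy ones are \emph{enrolled}.

To open a light vertex~$w$, the token visits each neighbor of~$w$ and comes back. The neighbor marks the edge as \emph{dead}. If the neighbor is enrolled, it reports this to its hub, defined next. Edges that are not dead are \emph{live}.

A heavy vertex~$w$ is enrolled during a scan. Unless it is the first vertex of the scan, it is reached over an edge from an enrolled vertex~$u$. The steps are:
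\begin{enumerate}
\item The first vertex of the scan draws a \emph{seed} of $O(\log n)$ words (Section~\ref{sub-search}). Any other vertex copies the seed from~$u$.
\item The vertex $w$ picks $k$ distinct neighbors uniformly at random, and the token visits them.
\item If a picked neighbor~$y$ was \emph{claimed} in this scan by a hub~$h$, then $w$ becomes a \emph{member} of~$h$, using the route $w,y,h$. Otherwise, $w$ becomes a \emph{hub} and a member of itself, and claims all $k$ picked neighbors. A new hub, other than the first, is linked to the hub of~$u$ by a route through~$u$.
\item The vertex $w$ sends its hub its ID, its route, and $k$ words of xors (Section~\ref{sub-search}).
\item The picked neighbors are considered in turn, and each one that is still unprocessed is processed recursively.
\end{enumerate}
Not counting the recursion, processing a vertex takes $O(k)$ messages.

A \emph{leftover edge} is an edge between an enrolled vertex and an unprocessed one. A scan from a heavy vertex~$v$ first enrolls~$v$. It then repeatedly searches for a leftover edge and processes its unprocessed endpoint. It stops when a search reports that there is none. The vertices processed by one of these top-level calls, recursion included, form a \emph{batch}. Thus, each search is preceded by a batch of its own.

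A scan ends with exactly the region of~$v$ enrolled, and with all light neighbors of this region opened. Scans are performed one at a time. It follows that leftover edges, and reports of dead edges, always belong to the current scan.

\begin{lemma}\label{L-hubs}
A scan has at most $n/k$ hubs. The token can \emph{tour} all of them, starting and ending at the first one, using $O(n/k)$ messages.
\end{lemma}

\begin{proof}
The hubs claim disjoint sets of $k$ vertices. Each hub but the first is linked to an earlier hub by a route of at most three edges. The links form a tree, and the token walks around it.
\end{proof}

\subsection{The one-sided sampling theorem}\label{sub-sample}

Assume for now that searches are correct, and that their results do not depend on samples that are yet to be drawn. Call a vertex \emph{small} if its degree is less than~$d$. As $c>4$, we have $d>k$, so vertices that are not small are heavy.

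Call a vertex \emph{weak} if it is small, or if more than a quarter of its neighbors are small. At most $sd$ edges touch small vertices. Hence there are at most $s+sd/(d/4)=5s$ weak vertices.

\begin{theorem}[One-sided $k$-out sampling]\label{T-sample}
With high probability:
\begin{enumerate}
\item[(a)] Between batches, every unprocessed vertex has fewer than $d/4$ leftover edges.
\item[(b)] Every batch contains a weak vertex or has at least $d/4$ vertices.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix a vertex~$y$. Whenever a neighbor of~$y$ draws its sample, it picks~$y$ with probability at least $k/n$, whatever happened earlier. The probability that $\lceil d/4\rceil$ neighbors draw their samples, and that the first $\lceil d/4\rceil$ to do so all miss~$y$, is at most $e^{-kd/(4n)}\le n^{-c/4}$. A picked vertex is processed by the end of the current batch. A union bound over~$y$ gives~(a).

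Next, suppose that a vertex draws its sample at a time when at least a quarter of its neighbors are heavy and not yet enrolled. It misses all of them with probability at most $(3/4)^k\le n^{-c/4}$. With high probability, this happens to no vertex.

Now let $W$ be a batch with $|W|<d/4$ and no weak vertex. Let $v$ be the last vertex of~$W$ to draw its sample. At most $\deg(v)/4$ neighbors of~$v$ are small. By~(a), fewer than $d/4$ were enrolled before the batch. Fewer than $d/4$ are in~$W$. As $\deg(v)\ge d$, at least a quarter of the neighbors of~$v$ are heavy and not yet enrolled when $v$ samples. So $v$ picks one of them. That vertex draws its sample later in the same batch, contradicting the choice of~$v$.
\end{proof}

Batches are disjoint, so there are at most $5s+4n/d$ searches.

\subsection{Main challenge: Finding a leftover edge}\label{sub-search}

If the names of the edges at a set of vertices are xored together, the edges inside the set cancel~\cite{AGM12,KKM13}. Binary search then isolates an edge that leaves the set~\cite{KKT15}. We cannot afford to involve all enrolled vertices in each search. We therefore split the edges into about $k^2/2$ blocks, in such a way that each vertex meets only $k$ blocks and each block meets only $O(n/k)$ vertices. Grids of this kind are familiar from distributed triangle listing~\cite{DLP12}.

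The seed of a scan consists of a hash function~$g$ and a field element~$\alpha$.

\paragraph{Buckets and blocks.}
The function $g$ maps IDs to $k$ \emph{buckets}. It is uniform and $\lambda$-wise independent, where $\lambda=\Theta(\log n)$. For example, take $\log k$ bits of the value of a random polynomial of degree less than~$\lambda$ over a large enough field of characteristic~2. For $L=\lceil 2n/k\rceil+\lambda$, a given bucket contains $L$ or more vertices with probability at most
\[ \binom n\lambda k^{-\lambda}\Big/\binom L\lambda\;\le\;\left(\frac{n}{k(L-\lambda)}\right)^{\lambda}\;\le\;2^{-\lambda}\;. \]
So, with high probability, all buckets in all scans have $O(n/k)$ vertices. The edge $\{u,w\}$ belongs to the \emph{block} $\{g(u),g(w)\}$.

\paragraph{Edge names.}
The \emph{code} of an edge whose endpoints have IDs $u<w$ is $uN+w$. The element $\alpha$ is uniform in $\mathrm{GF}(2^\beta)$, where $\beta=\Theta(\log n)$ is large enough. The \emph{name} of an edge~$e$ is $\alpha^{\mathrm{code}(e)}$. For a fixed nonempty set of edges, the xor of the names is a nonzero polynomial in~$\alpha$ of degree less than $N^2$. It vanishes with probability at most $N^2/2^\beta$.

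\paragraph{What the hubs store.}
In step~4, the vertex $w$ sends, for each bucket~$j$, the xor of the names of its live edges into bucket~$j$. The hub xors this value into its entry for the block $\{g(w),j\}$. When a member reports a dead edge, the hub xors the name of that edge into the entry of its block, thereby removing it.

\begin{lemma}\label{L-xor}
Between batches, the xor of the entries of all hubs for a block equals the xor of the names of the leftover edges in this block.
\end{lemma}

\begin{proof}
Consider an edge of the block at a vertex enrolled in this scan. If its other endpoint is opened, the edge is dead and contributes nothing. If its other endpoint is enrolled, the edge contributes twice and cancels. Otherwise it is a leftover edge, and contributes once.
\end{proof}

\paragraph{The search.}
A \emph{test} computes the xor of the names of some set of leftover edges, and declares the set nonempty if the result is nonzero. A search has three stages.
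\begin{enumerate}
\item Test whether there is any leftover edge. If there is, find the first block $\{i,j\}$ that contains one, by binary search in a fixed order of the blocks. By Lemma~\ref{L-xor}, an interval of blocks is tested in one tour.
\item Find the leftover edge of smallest code in this block, again by binary search. An interval of codes is tested in one tour, in which each hub polls its members in buckets $i$ and~$j$. A polled member returns the xor of the names of its live edges in the block whose codes lie in the interval. Edges cancel as in Lemma~\ref{L-xor}.
\item The code reveals both endpoints. One more tour finds the hub of the enrolled endpoint, and the token moves from there to the edge. After the ensuing batch, it returns to the first hub.
\end{enumerate}

\begin{lemma}\label{L-search}
With high probability, all searches are correct, each of them uses $O((n/k)\log n)$ messages, and the conclusions of Theorem~\ref{T-sample} hold.
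\end{lemma}

\begin{proof}
A search performs $O(\log n)$ tests. Each needs one tour, and polls $O(n/k)$ vertices over routes of at most two edges.

Consider the ideal execution, in which every test is answered correctly. Theorem~\ref{T-sample} applies to it, and it does not depend on the elements~$\alpha$. It contains $O(n\log n)$ tests. By a union bound, with high probability none of the nonempty sets that it tests has xor zero. In that case the real execution is the ideal one.
\end{proof}

\subsection{A single start}\label{sub-single}

An edge becomes \emph{known}, to both endpoints, when one of them is opened, when it is picked in a sample, or when it is returned by a search. The traversal is a depth-first search on the known edges. When it first arrives at a vertex~$v$ that is still unprocessed, it pauses to open~$v$ if $v$ is light, or to run a scan from~$v$ if $v$ is heavy. In any case, it then continues along all edges that are known at~$v$ at that time.

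\begin{lemma}\label{L-traversal}
With high probability, the traversal visits all vertices and returns to the initiator. Moreover, any initial part of it in which $x$ vertices are processed and $\sigma$ searches are begun uses $O(kx+\sigma(n/k)\log n)$ messages.
\end{lemma}

\begin{proof}
When the depth-first search continues from a light vertex, all edges of that vertex are known. When it first continues from a vertex of a region, the scan of that region is over. The region is then connected by known edges, and all edges from it to light vertices are known. The set of vertices reached is thus closed under adjacency, and so equals~$V$.

There are at most $kx+\sigma$ known edges, and the depth-first search crosses each of them $O(1)$ times. Processing takes $O(kx)$ messages, and the searches are covered by Lemma~\ref{L-search}.
\end{proof}

As $\sigma\le 5s+4n/d$ and $(n/d)(n/k)\log n=n/c$, this proves Theorem~\ref{T-upper} for a single start.

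\subsection{Several initiators}\label{sub-many}

Korach, Kutten and Moran~\cite{KKM90} showed how to turn a traversal into an election at a logarithmic cost. We give a self-contained variant, which uses the local maximum rule of Peterson~\cite{Pet82} and of Dolev, Klawe and Rodeh~\cite{DKR82}.

Traversals run on \emph{levels} $0,1,2,\ldots$, and each level has its own state at every vertex. A traversal is identified by its level and the ID of its initiator. It \emph{owns} its initiator, and every vertex that it is the first on its level to reach. An owned vertex remembers the neighbor from which the token first came, its \emph{parent}. A vertex woken by the adversary starts a traversal on level~0, unless it is already owned there.

If the token of~$q$ reaches a vertex owned by another traversal~$q'$ of the same level, it stops for good, and we write $q\to q'$. If $q<q'$, a notice ``hit by a smaller ID'' is sent along parent pointers to~$q'$. If $q>q'$, a notice ``stopped by a smaller ID'' is sent one step back, and then along parent pointers to~$q$. On each level, a vertex forwards at most one notice of each kind. An initiator that receives both kinds is \emph{promoted}. It starts a traversal on the next level, unless it is already owned there. An initiator whose traversal ends is the leader, and announces this along its tree.

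Draw in advance independent random bits for every possible initiator on each of the first $\log n+1$ levels. Whatever the adversary does, an actual traversal is an initial part of the run that its bits would produce in isolation. With high probability, Lemmas~\ref{L-search} and~\ref{L-traversal} hold for all these runs. We assume that they do.

\begin{lemma}\label{L-levels}
If exactly one traversal is ever started on a level, then it ends, and nobody is promoted. If $t\ge2$ traversals are started, then none of them ends, and between $1$ and $t/2$ initiators are promoted.
\end{lemma}

\begin{proof}
A lone traversal is never stopped. If $t\ge2$, no traversal can visit the initiator of another, so all are eventually stopped. The arrows then contain a cycle, and the largest ID on it receives both notices.

For every promoted~$q'$, choose some $q<q'$ with $q\to q'$. This~$q$ is not promoted, since it was stopped by a larger ID. As only one arrow leaves~$q$, it is chosen at most once. So at most half are promoted.
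\end{proof}

There are therefore at most $\log n+1$ levels, and a unique leader. On any one level the traversals process disjoint sets of vertices, so their batches are disjoint. By Theorem~\ref{T-sample}, they begin at most $5s+4n/d$ searches in total. By Lemma~\ref{L-traversal}, the level costs $O(nk+(s/k)n\log n)$ messages, including $O(n)$ for the notices. This completes the proof of Theorem~\ref{T-upper}.

\section{Proof of the lower bound}\label{S-lower}

\subsection{Overview of the proof}

The hard graph is a dense random core with about $s$ sleeping leaves, whose IDs look like IDs of core vertices. The difficulty is that every core edge is known to both of its endpoints. The inputs are therefore highly dependent, and this is just what the xors exploit.

To remove the dependence we choose, in the analysis only, a random set~$R$ of at most $\sqrt s$ core vertices. We guess everything that they send and receive. The edges from any other vertex~$u$ into~$R$ then act as private random bits of~$u$, which we call its \emph{mask}. If $u$ communicates much less than $\sqrt s$ bits, its mask hides whether it has a leaf. Waking all leaves then has probability $e^{-\Omega(s)}$, which is too small to make up for the guess. Trading a guessed transcript against an exponentially small success probability is a standard step in communication complexity. The work lies in the masking lemma of Section~\ref{sub-mask}.

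\subsection{The hard distribution}\label{sub-hard}

Let $p=\lfloor n/2\rfloor$, $Q=p^2$ and $\theta=s/(2p)\le1/2$, where we take $s$ to be an integer. Choose the following independently:
\begin{itemize}
\item a uniform bit $X_{uw}=X_{wu}$ for each pair of distinct $u,w\in[p]$;
\item for each $u\in[p]$, uniform $z_u,y_u\in[Q]$, a uniform $v_u\in[p]$, and a bit $b_u$ that equals~1 with probability~$\theta$.
\end{itemize}
The core vertex~$u$ has ID $(u,z_u)$. Core vertices $u$ and~$w$ are adjacent if $X_{uw}=1$. If $b_u=1$, $v_u\ne u$ and $X_{uv_u}=0$, then $u$ also has a leaf, whose ID is $(v_u,y_u)$. Only core vertex~1 is woken by the adversary.

The neighbors of~$u$ are described by its \emph{row}, a function from $[p]\setminus\{u\}$ to $[Q]\cup\{\bot\}$. The entry at~$w$ is $z_w$ if $X_{uw}=1$, it is $y_u$ if $w=v_u$ and $u$ has a leaf, and it is $\bot$ otherwise.

An instance is \emph{valid} if its vertices have distinct IDs and it is a graph of the kind described in Theorem~\ref{T-lower}. By Chernoff bounds, this has probability $1-o(1)$. Indeed, with probability $1-O(p/Q)$, all $2p$ pairs $(u,z_u)$ and $(v_u,y_u)$ are distinct. Call this last event~$\mathcal D$.

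It is enough to consider synchronous algorithms that use $T=n^{O(1)}$ rounds. An asynchronous algorithm run with unit delays, and with ties broken by ID, is of this kind, since it sends its $M\le n^2$ messages within $M+1$ rounds. By averaging, we fix all random bits so that the algorithm succeeds on the random instance with probability at least $1/2-o(1)$.

On a valid instance, let $t\le T$ be the largest number of initial rounds in which at most $M$ messages are sent. On an invalid one, let $t=0$. The \emph{transcript}~$\pi$ consists of~$t$ and all messages sent in these rounds, with their rounds and the IDs of their endpoints. We say that the run \emph{succeeds} if the instance is valid and every leaf is sent a message in~$\pi$.

The \emph{history} $\tau_u$ of a core vertex~$u$ consists of $t$, $z_u$, and the messages of~$\pi$ sent by or to~$u$. We encode histories by a prefix-free code, using $\kappa=O(\log n)$ bits per message and $\kappa$ further bits. Thus, we always have
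\[ \sum_u|\tau_u|\;\le\; p\ell\;,\qquad\text{where }\ \ell=\kappa(2M/p+1)\;. \]
We assume that $\ell\le10^{-4}\sqrt s$ and derive a contradiction. For large enough~$c'$, this gives $M=\Omega(n\sqrt s/\log n)$.

For a history~$\tau$ of~$u$, let $A_u(\tau)$ be the set of rows that are \emph{consistent} with it. These are the rows on which~$u$, given the label and incoming messages listed in~$\tau$, sends exactly the listed outgoing messages in the first $t$ rounds. The actual row of~$u$ always belongs to $A_u(\tau_u)$.

\subsection{The masking lemma}\label{sub-mask}

Let $U$ be a set of $p-1$ positions. For $x\in\{0,1\}^U$ and $z\in[Q]^U$, let $\rho(x,z)$ be the row whose entry at~$w$ is $z_w$ if $x_w=1$, and $\bot$ otherwise.

\begin{lemma}\label{L-mask}
Let $x$ and $z$ be uniform and independent. Let $\tau$ be a random codeword of a prefix-free code, arbitrarily correlated with $(x,z)$, and let $h=\EE|\tau|$. Suppose that each codeword~$\omega$ has a set $A(\omega)$ of rows, and that $\rho(x,z)\in A(\tau)$ always holds.

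Let $1\le r\le p/2$. Independently of the above, choose uniformly a size $j\in\{0,\ldots,r-1\}$, a set $R\subseteq U$ of size~$j$, a position $v\in U\setminus R$, and a label $y\in[Q]$. Let $a$ be the fraction of the $2^j$ ways of resetting $x$ on~$R$ for which the row lies in $A(\tau)$. Let $a(y)$ be the same fraction when, in addition, the entry at~$v$ is overwritten by~$y$. Then
\[ \PP\bigl[\,x_v=0\text{ and }a(y)<a/4\,\bigr]\;\le\;\frac{14h}{r}+\sqrt{\frac hp}\;. \]
\end{lemma}

\begin{proof}
We first bound the probability with the true label $z_v$ in place of~$y$. Generate $R$ and~$v$ from a random ordering $w_1,w_2,\ldots$ of~$U$, by setting $R=\{w_1,\ldots,w_j\}$ and $v=w_{j+1}$. Fix the ordering, fix~$z$, and fix a codeword~$\omega$.

Let $f_i(x)$ be the fraction of the ways of resetting $x$ on $\{w_1,\ldots,w_i\}$ for which the row lies in $A(\omega)$. Then $f_0$ is the indicator of $\rho(x,z)\in A(\omega)$. Also, $f_{i+1}(x)$ is the average of the two values that $f_i$ takes as $x_{w_{i+1}}$ varies. Call $i\in\{0,\ldots,r-1\}$ \emph{skewed} if one of these two values is less than a quarter of the other. This does not depend on $x_{w_1},\ldots,x_{w_{i+1}}$.

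By concavity, the average of the two values of $\sqrt{f_i}$ is at most $\sqrt{f_{i+1}}$. If $i$ is skewed, it is at most $\sqrt{f_{i+1}}/\gamma$, where $\gamma=\sqrt{10}/3$. This is because $(1+\xi)/\sqrt{2(1+\xi^2)}\le 3/\sqrt{10}$ for $0\le\xi\le1/2$. Let $\nu_i$ be the number of skewed indices that are at least~$i$. Averaging over $x_{w_{i+1}}$ gives
\[ \EE_x\bigl[\sqrt{f_i}\,\gamma^{\nu_i}\bigr]\;\le\;\EE_x\bigl[\sqrt{f_{i+1}}\,\gamma^{\nu_{i+1}}\bigr]\;. \]
As $f_r\le1$ and $\nu_r=0$, we get $\EE_x[f_0\,\gamma^{\nu_0}]\le1$.

Multiply this by $2^{-|\omega|}$ and sum over all codewords. By Kraft's inequality the sum is at most~1. Keep only the term $\omega=\tau$, for which $f_0=1$, and let $\nu$ be the value of~$\nu_0$ for this term. Then $\EE[2^{-|\tau|}\gamma^{\nu}]\le1$. By Jensen's inequality, $\EE[\nu]\le h/\log\gamma\le14h$. If $x_v=0$ and $a(z_v)<a/4$, then the index~$j$ is skewed. Since $j$ is uniform and independent of everything that determines which indices are skewed,
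\begin{equation}\label{eq-true}
\PP\bigl[\,x_v=0\text{ and }a(z_v)<a/4\,\bigr]\;\le\;14h/r\;.
\end{equation}

It remains to replace $z_v$ by~$y$. Let $F=\{w\in U\setminus R: x_w=0\}$, and let $Y=(x,R,z_{U\setminus F})$. For $v\in F$, the number~$a$ and the function $a(\cdot)$ are determined by $Y$, $\tau$ and~$v$. Given~$Y$, the labels $z_w$, for $w\in F$, are independent and uniform. Hence the sum over $w\in F$ of the mutual informations between $z_w$ and~$\tau$ is, on average over~$Y$, at most $H(\tau)\le h$.

The position~$v$ takes each value with probability at most $2/p$. Consider the Kullback--Leibler divergence of the law of~$z_v$, given $(Y,\tau,v)$, from the uniform law, and count it as zero if $v\notin F$. Its expectation is at most $2h/p$ bits. By the inequalities of Pinsker and Jensen, the corresponding expected total variation distance is at most $\sqrt{h/p}$. Replacing $z_v$ by~$y$ thus increases the probability in~\eqref{eq-true} by at most this amount.
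\end{proof}

\subsection{Counting transcripts}\label{sub-count}

Let $r=\lceil\sqrt s\rceil$. Independently of the instance, choose a uniform size in $\{0,\ldots,r-1\}$ and a uniform set $R\subseteq[p]$ of that size. The \emph{mask} of a vertex $u\notin R$ is $m_u=(X_{uw})_{w\in R}$. Let $Z$ consist of~$R$ and all the variables of the instance, except for the pairs $(m_u,b_u)$ with $u\notin R$.

Given~$Z$, these pairs are independent, and the row of $u\notin R$ is a function of $(m_u,b_u)$ alone. For a transcript~$\pi$ and $b\in\{0,1\}$, let $a_u^b$ be the fraction of masks~$m$ for which the row given by $(m,b)$ lies in $A_u(\tau_u)$. Let $\Gamma=\Gamma(Z,\pi)$ be the set of core vertices $u\notin R$ such that:
\begin{itemize}
\item $v_u\notin R\cup\{u\}$ and $X_{uv_u}=0$;
\item $\pi$ contains no message from~$u$ to the ID $(v_u,y_u)$;
\item $a_u^1\ge a_u^0/4$.
\end{itemize}
These vertices have woken no leaf, but could well have had one.

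\begin{lemma}\label{L-many}
For the actual transcript, $\PP[|\Gamma|<p/10]\le 0.03+o(1)$.
\end{lemma}

\begin{proof}
Call $u$ \emph{eligible} if $u\notin R$, $b_u=0$, $v_u\notin R\cup\{u\}$ and $X_{uv_u}=0$. With probability $1-o(1)$, every core vertex has at least $0.45p$ core non-neighbors outside~$R$. Given $X$ and~$R$ with this property, the vertices outside~$R$ are eligible independently, each with probability at least $0.225$. So, with probability $1-o(1)$, at least $p/5$ vertices are eligible. Under~$\mathcal D$, an eligible vertex belongs to~$\Gamma$ unless $a_u^1<a_u^0/4$.

Fix~$u$ and condition on $b_u=0$. The instance then does not depend on $v_u$, $y_u$ or~$R$, and the row of~$u$ is distributed as $\rho(x,z)$. For each size of~$R$, given that $u\notin R$ and $v_u\notin R\cup\{u\}$, the triple $(R,v_u,y_u)$ is distributed as in Lemma~\ref{L-mask}, with $a_u^0=a$ and $a_u^1=a(y)$ when $x_v=0$. Hence $u$ is eligible and has $a_u^1<a_u^0/4$ with probability at most $14h_u/r+\sqrt{h_u/p}$, where
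\[ h_u\;=\;\EE\bigl[|\tau_u|\bigm| b_u=0\bigr]\;\le\;2\,\EE|\tau_u|\;. \]
The average of the $h_u$ is at most $2\ell$. The expected number of such vertices is therefore at most $p\,(28\ell/r+\sqrt{2\ell/p})\le(0.003+o(1))p$. By Markov's inequality, it reaches $p/10$ with probability at most $0.03+o(1)$.
\end{proof}

The \emph{script} of a transcript consists of~$t$ and the histories of the vertices in~$R$.

\begin{lemma}\label{L-script}
Fix a value of~$Z$ that satisfies~$\mathcal D$, and fix a script. Given~$Z$, the probability that the run succeeds, has this script, and has $|\Gamma|\ge p/10$, is at most $e^{-s/100}$.
\end{lemma}

\begin{proof}
Consider the transcripts~$\pi$ that have this script and occur for some instance that agrees with~$Z$. For each of them, let $B_\pi$ be the event that the row of every $u\notin R$ lies in $A_u(\tau_u)$, where $\tau_u$ is taken from~$\pi$. Nothing is required of the vertices in~$R$, so
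\[ \PP[B_\pi\mid Z]\;=\;\prod_{u\notin R}\bigl((1-\theta)a_u^0+\theta a_u^1\bigr)\;. \]

We claim that the events $B_\pi$ are disjoint. Suppose that some choice of rows lies in both $B_\pi$ and $B_{\pi'}$, and consider the first round in which $\pi$ and~$\pi'$ differ. The vertices of~$R$ send the same messages in this round, as the scripts are equal. A core vertex outside~$R$ has received the same messages so far, and has one row that is consistent with both histories, so it too sends the same messages. A leaf sends something only if it has already received a message. In that case it exists in both runs, with the same ID, neighbor and received messages. So the two rounds do not differ, a contradiction.

If the run has transcript~$\pi$, then $B_\pi$ holds. If it also succeeds, then $b_u=0$ for every $u\in\Gamma(Z,\pi)$, since otherwise $u$ would have a leaf that is never woken. Requiring $b_u=0$ multiplies the factor of~$u$ in the product by
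\[ \frac{(1-\theta)a_u^0}{(1-\theta)a_u^0+\theta a_u^1}\;\le\;\frac1{1+\theta/4}\;\le\;e^{-\theta/5}\;. \]
If $|\Gamma(Z,\pi)|\ge p/10$, the run therefore succeeds with transcript~$\pi$ with probability at most
\[ e^{-\theta p/50}\,\PP[B_\pi\mid Z]\;=\;e^{-s/100}\,\PP[B_\pi\mid Z]\;. \]
Summing over the disjoint events $B_\pi$ proves the lemma.
\end{proof}

We can now finish. As $R$ is independent of the run, the histories of its vertices have expected total length at most $r\ell$. With probability at least $0.9$, their total length is at most $10r\ell\le s/500$. For each~$R$ there are at most $(T+1)2^{s/500+1}$ scripts of such length. By Lemmas~\ref{L-many} and~\ref{L-script}, the run succeeds with probability at most
\[ 0.1+0.03+o(1)+(T+1)\,2^{s/500+1}e^{-s/100}\;=\;0.13+o(1)\;, \]
where we used $s\ge\log^2n$ and $T=n^{O(1)}$. This contradicts the success probability of $1/2-o(1)$, and proves Theorem~\ref{T-lower}.

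\appendix

\section{Networks of unknown size}\label{A-n}

In the model of~\cite{RT}, vertices know only an upper bound on $\log|V|$ that is correct up to a constant factor. The upper bounds of Theorem~\ref{T-main} hold there too. Let $n=|V|$, and suppose that only~$N$ is known. The parameters $\lambda$ and~$\beta$ can be set from~$N$, so it remains to choose~$k$.

A traversal makes a sequence of attempts, each with fresh state and fresh random bits. Ownership and parent pointers are kept from one attempt to the next. The first attempt uses the smallest power of two $k\ge\log N$, and each further attempt doubles~$k$. The token counts the messages sent and the vertices visited in the current attempt. If the first count exceeds $Ck$ times the second, for a large constant~$C$, the token returns to the initiator and the next attempt begins.

An attempt that ends by itself has visited all vertices, since that part of Lemma~\ref{L-traversal} uses only the correctness of the tests. Let $k^*$ be the smallest power of two that is at least $\sqrt{n\log N}$. With this value a search costs $O(k^*)$ messages, and there is at most one search for each processed vertex. So, with high probability, the attempt with $k=k^*$ is never abandoned.

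A traversal that owns $x$ vertices thus uses $O(k^*x)$ messages over all its attempts. Each level of Section~\ref{sub-many} then costs $O(n^{3/2}\log^{1/2}n)$ messages, as before.

\end{document}
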